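\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tf}{\tilde f}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\hf}{HF}
\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Periodic points in arbitrary symplectic mapping classes]{Periodic points of symplectic diffeomorphisms of tori and K\"ahler manifolds in arbitrary mapping classes}
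\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a symplectic diffeomorphism of a $2n$-dimensional torus whose mean rotation numbers are rational has infinitely many periodic points, whatever its mapping class and without any nondegeneracy assumption. The main step is a version of the Conley conjecture for maps that are only homotopic to the identity, valid on all closed K\"ahler manifolds of nonpositive curvature. It also yields closed manifolds, such as the fake projective planes, on which every symplectic diffeomorphism has infinitely many periodic points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Rational symplectic diffeomorphisms of tori}
Conley conjectured in 1984 that Hamiltonian diffeomorphisms of tori have infinitely many periodic points. After the weakly nondegenerate case had been treated by Salamon and Zehnder \cite{SZ}, the conjecture was proved by Hingston \cite{Hi}. Ginzburg \cite{Gi} extended it to all closed symplectically aspherical manifolds.

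On surfaces one knows what replaces the Hamiltonian hypothesis. Le Calvez \cite{LC} described the conservative homeomorphisms with finitely many periodic points in all mapping classes; see also \cite{AZ} for Dehn twists of the torus. Prasad \cite{Pr} and Guih\'eneuf, Le Calvez and Passeggi \cite{GLP} showed that a rationality condition on the mean rotation forces infinitely many periodic points. In particular, an area preserving diffeomorphism of $\T^2$ can have finitely many periodic points only if it has an irrational mean rotation number. We show that this remains true in every dimension.

Let $\T^{2n}=\R^{2n}/\Z^{2n}$ carry a constant symplectic form $\om$, with arbitrary periods. A lift of a symplectic diffeomorphism $\phi$ can be written uniquely as
\[
\tilde\phi(x)=Ax+b+g(x),
\]
where $A\in\mathrm{GL}(2n,\Z)$ preserves $\om$ and $g$ is periodic with zero mean. We call $\phi_\aff(x)=Ax+b$ the \emph{affine part} of $\phi$. Since symplectic maps preserve Lebesgue measure, $\phi\mapsto\phi_\aff$ is a homomorphism.

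\begin{definition}
Let $\ell$ be an integral covector with $\ell\circ A=\ell$. The \emph{mean rotation number} of $\phi$ along $\ell$ is
\[
\int_{\T^{2n}}\ell(\tilde\phi(x)-x)\,dx=\ell(b)\in\R/\Z .
\]
We say that $\phi$ is \emph{rational} if all its mean rotation numbers are rational.
\end{definition}

\begin{thm}\label{thm:tori}
Every rational symplectic diffeomorphism of $(\T^{2n},\om)$ has infinitely many periodic points.
\end{thm}

No weaker condition on the affine part would do. Indeed, if $\ell(b)$ is irrational, then $\ell$ semiconjugates $\phi_\aff$ to an irrational rotation, so that $\phi_\aff$ has no periodic points.

Theorem~\ref{thm:tori} is Hingston's theorem when $\phi$ is symplectically isotopic to the identity. It follows from Nielsen theory when no eigenvalue of $A$ is a root of unity, and there are related results for twist maps of $T^*\T^n$; see \cite{Go}. The difficulty in general is that, for $n\geq2$, one does not know how to connect $\phi$ to $\phi_\aff$ by a symplectic isotopy. The next result shows that $\phi$ nevertheless inherits the fixed point classes of its affine part.

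\begin{thm}\label{thm:classes}
Every symplectic diffeomorphism $\phi$ of $(\T^{2n},\om)$ satisfies
\[
\#\Fix(\phi)\geq\#\pi_0\big(\Fix(\phi_\aff)\big).
\]
\end{thm}

\subsection{K\"ahler manifolds of nonpositive curvature}
Theorem~\ref{thm:classes} implies Theorem~\ref{thm:tori} when $A$ has infinite order. The remaining case is part of a more general statement.

Let $(M^{2n},\om)$ be a closed connected K\"ahler manifold of nonpositive sectional curvature, with universal cover $X$ and deck group $\Gamma$. A symplectic diffeomorphism $f$ of $M$ is homotopic to the identity exactly when it has an \emph{equivariant lift}, that is, a lift $\tf\colon X\to X$ commuting with $\Gamma$. Such a lift has a flux $\Flux(\tf)\in\h^1(M;\R)$. Its value on a loop is the area swept out by the loop under the geodesic homotopy from the identity to $f$; see Section~\ref{sec:flux}. A point of $M$ is called a \emph{contractible} $k$-periodic point if its lifts are fixed by $\tf^k$.

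\begin{thm}\label{thm:kahler}
Let $f$ be a symplectic diffeomorphism of $M$ having an equivariant lift with zero flux. If $f$ has finitely many contractible fixed points, then every sufficiently large prime is the minimal period of a contractible periodic point. In particular, $f$ always has infinitely many periodic points.
\end{thm}

Here $f$ need not be isotopic to the identity, even smoothly. On sufficiently rigid manifolds the hypothesis is satisfied by an iterate of any map.

\begin{cor}\label{cor:all}
Suppose moreover that $\mathrm{Out}(\Gamma)$ is finite and $b_1(M)=0$. Then every symplectic diffeomorphism of $M$ has infinitely many periodic points.
\end{cor}

By Mostow rigidity \cite{Mo} and Matsushima's vanishing theorem \cite{Ma}, the corollary applies to every closed manifold covered by an irreducible bounded symmetric domain of rank at least two. It also applies to compact ball quotients with $b_1=0$, such as the fake projective planes. We are not aware of earlier published examples of dimension greater than two with this property.

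\begin{remark}
Previous work on periodic points of non-Hamiltonian maps of closed manifolds of higher dimension, for instance \cite{Ba}, concerns symplectic isotopies. So do the known theorems on symplectically degenerate maxima, including the one of Bai, Shelukhin, Wilkins and Xu \cite{BSWX} for Hamiltonian diffeomorphisms of arbitrary closed manifolds. We do not treat nonzero rational flux on manifolds that are not flat, and we leave open the analog of Theorem~\ref{thm:tori} for general closed symplectic manifolds.
\end{remark}

\subsection{Proof overview}
Since there is no isotopy, we cannot compute the Floer homology of $f$ by continuation. Instead, we regard the graph of $\tf$ as a closed exact Lagrangian in $(X\times X)/\Gamma$. For a torus this space is the cotangent bundle, a classical observation used for example by Chaperon \cite{Ch}. In general, an adaptation of an argument of McDuff \cite{Mc} moves the graph into a Weinstein neighborhood of the diagonal. The classification of nearby Lagrangians up to Floer-theoretic equivalence \cite{FSS,Na,Ab,Kr} then shows that every iterate of $f$ has the Floer homology of the identity, up to a shift of degree. It also gives Theorem~\ref{thm:classes}.

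Suppose that infinitely many primes are not periods. As in \cite{SZ,Gi}, a comparison of mean indices produces a symplectically degenerate maximum. The same comparison determines the unknown shift.

It remains to show that such a fixed point forces new periodic orbits. This is done in Section~\ref{sec:sdm} on the mapping torus of $f$. The argument follows the scheme of Ginzburg \cite{Gi} and Ginzburg--G\"urel \cite{GG09}. Atallah, Bator\'eo and Ferreira \cite[Section~3]{ABF} carried that scheme over to isotopies with nonzero flux by making the twisting trivial near the orbit, and we use the same device. We replace the explicit analysis of model Hamiltonians by displacement energy estimates.

\section{Preliminaries}

All homology groups have coefficients in $\Z/2$ unless otherwise indicated. We use the sign conventions of \cite{Gi,GG09}. Thus a constant orbit has action $\int H_t\,dt$, and an inequality $H\geq H'$ induces a map from the filtered Floer homology of $H$ to that of $H'$. The grading is such that a nondegenerate maximum with small Hessian has index $n$.

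\subsection{Graphs and flux}\label{sec:flux}
Let $J$ be the complex structure of $X$, and put $W=(X\times X)/\Gamma$ for the diagonal action. With $\Omega=-\om\oplus\om$ and $I=(-J,J)$, this is a K\"ahler manifold covering $M\times M$. It retracts onto the diagonal, which we identify with $M$.

For $x,y\in X$ let $\gamma\colon[0,1]\to X$ be the geodesic from $x$ to $y$. For a tangent vector $w=(\xi,\eta)$ at $(x,y)$, let $Y$ be the Jacobi field along $\gamma$ with boundary values $\xi$ and $\eta$. Define a $1$-form on $W$ by
\[
\beta(w)=\int_0^1\om(\gamma',Y)\,dt .
\]
The function $|Y|$ is convex, so
\begin{equation}\label{eq:beta}
|\beta(w)|\leq d(x,y)\,|w| .
\end{equation}
Choose a primitive $\lambda$ of $\om$ on $X$ and put $a(x,y)=\int_\gamma\lambda$. The first variation formula gives $\beta=\mathrm{pr}_2^*\lambda-\mathrm{pr}_1^*\lambda-da$ on $X\times X$. Hence $d\beta=\Omega$.

The graph of an equivariant lift $\tf$ projects to a closed embedded Lagrangian $L_{\tf}\subset W$ diffeomorphic to $M$. Let $\beta_{\tf}$ be the pullback of $\beta$ to $M$ by $x\mapsto(x,\tf x)$, and set $\Flux(\tf)=[\beta_{\tf}]$. The flux vanishes if and only if $L_{\tf}$ is exact.

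\begin{lem}\label{lem:add}
For equivariant lifts, $\Flux(\tf\tilde g)=\Flux(\tf)+\Flux(\tilde g)$.
\end{lem}

\begin{proof}
The form $\beta_{\tf\tilde g}-g^*\beta_{\tf}-\beta_{\tilde g}$ is the differential of
\[
a(x,\tilde gx)+a(\tilde gx,\tf\tilde gx)-a(x,\tf\tilde gx).
\]
This is the symplectic area of a geodesic triangle, so it is $\Gamma$-invariant. Finally, $g$ acts trivially on $\h^1(M;\R)$.
\end{proof}

The next lemma is familiar for isotopies. We give a proof that does not use one.

\begin{lem}\label{lem:mean}
Let $M=\T^{2n}$ and $\tf(x)=x+D(x)$, where $D$ is periodic with zero mean. Then $\Flux(\tf)=0$.
\end{lem}

\begin{proof}
Choose a smooth $\tau\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$, and let $h(t,x)=x+\tau(t)D(x)$. Since $f$ is symplectic, $\sigma=h^*\om$ descends to a closed form on $S^1\times\T^{2n}$. Integration over $t$ shows that its class is $[\om]+[dt]\cup\Flux(\tf)$.

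For a constant $1$-form $\theta$ we have
\[
0=h^*(\theta\wedge\om^n)=\big(\theta+d(\tau\,\theta(D))\big)\wedge\sigma^n
\]
on $[0,1]\times\T^{2n}$. Integrating and applying Stokes' theorem, we obtain
\[
n\int_{\T^{2n}}\theta\wedge\beta_{\tf}\wedge\om^{n-1}=\int_{\T^{2n}}\theta(D)\,\om^n=0 .
\]
The pairing on $\h^1(\T^{2n};\R)$ on the left is nondegenerate, which proves the claim.
\end{proof}

\subsection{Exact Lagrangians}
We use the following theorem of Abouzaid \cite{Ab} and Kragh \cite{Kr}, which builds on work of Fukaya--Seidel--Smith \cite{FSS} and Nadler \cite{Na}.

\begin{thm}\label{thm:nearby}
Let $N$ be a closed connected manifold and $L\subset T^*N$ a closed connected exact Lagrangian. Then the Maslov class of $L$ vanishes, and $L$ is isomorphic to a shift of the zero section in the wrapped Fukaya category over $\Z/2$.
\end{thm}

In particular, $\hf_*(L,N)\cong\h_*(N)$ up to a shift. Moreover, $L$ meets the conormal bundle of every nonempty closed submanifold $E\subset N$, since their Floer homology is $\h_*(E)\neq0$.

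\begin{lem}\label{lem:shrink}
Every closed exact Lagrangian in $(W,\beta)$ can be moved into any given neighborhood of the diagonal by a compactly supported Hamiltonian isotopy.
\end{lem}

\begin{proof}
The function $u=d(x,y)^2/2$ is smooth and proper on $W$, and its critical set is the diagonal. Let $\Pi$ be parallel transport along $\gamma$. The second variation formula and the curvature assumption give
\[
\Hess u(w,w)\geq\int_0^1|Y'|^2\,dt\geq|\eta-\Pi\xi|^2 .
\]
Put $\beta_1=-du\circ I$ and $\Omega_1=d\beta_1$. Since $\Pi$ commutes with $J$,
\[
\Omega_1(w,Iw)=\Hess u(w,w)+\Hess u(Iw,Iw)\geq|\eta-\Pi\xi|^2+|\eta+\Pi\xi|^2=2|w|^2 .
\]
Thus $\Omega_t=(1-t)\Omega+t\Omega_1$ satisfies $\Omega_t(w,Iw)\geq|w|^2$ for $t\in[0,1]$.

Define $V_t$ by $\iota_{V_t}\Omega_t=\beta-\beta_1$. By \eqref{eq:beta} we have $|V_t|\leq|\beta-\beta_1|\leq3\,d(x,y)$, so the flow of $V_t$ is complete. By Moser's argument its time-one map is an exact symplectomorphism $(W,\beta)\to(W,\beta_1)$ fixing the diagonal.

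The Liouville field of $\beta_1$ is the gradient of $u$ for the metric $\Omega_1(\cdot,I\cdot)$. Its backward flow carries any compact set into any neighborhood of the diagonal. It moves a closed exact Lagrangian through exact Lagrangians, and such an isotopy is induced by a compactly supported Hamiltonian.
\end{proof}

\subsection{Floer homology on the mapping torus}\label{sec:floer}
Until the end of Section~\ref{sec:sdm}, $\tf$ is an equivariant lift with zero flux. Let $M_f$ be the quotient of $\R\times M$ by $(t+1,x)\sim(t,f(x))$. For $k\geq1$ put
\[
\cP_k=\{\gamma\colon\R\to X \mid \gamma(t)=\tf^k\gamma(t+k)\}/\Gamma .
\]
Its elements are loops in $M_f$ going $k$ times around the base circle. The constant paths are the contractible $k$-periodic points.

The space $\cP_k$ is connected and homotopy equivalent to the space of paths in $W$ from the diagonal to $L_{\tf^k}$. The periods of the action and of the index on $\cP_k$ are those of the Liouville and Maslov classes of $L_{\tf^k}$. The former vanishes by Lemma~\ref{lem:add}, and the latter by Lemma~\ref{lem:shrink} and Theorem~\ref{thm:nearby}. Therefore the action $\cA$, the Conley--Zehnder index and the mean index $\Delta$ are defined on $\cP_k$ up to additive constants. We fix these for $k=1$ and then require that
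\[
\cA(x^k)=k\cA(x),\qquad\Delta(x^k)=k\Delta(x),
\]
where $x^k$ is the $k$-th iterate of $x$.

As $\pi_2(M)=0$, the standard construction \cite{DS} gives $\Z$-graded filtered Floer homology groups on $\cP_k$. They are defined for $f$ and for its perturbation by any Hamiltonian function on $M_f$. They have the usual long exact sequences and monotone homotopy maps. Endpoints of action intervals are always chosen outside the relevant action spectra, which are closed sets of measure zero. We write $\hf_*(\tf^k)$ for the total homology.

\begin{prop}\label{prop:total}
For each $k\geq1$ there is an integer $s_k$ such that
\[
\hf_{j+s_k}(\tf^k)\cong\h_{j+n}(M)\quad\text{for all }j .
\]
\end{prop}

\begin{proof}
Fixed point Floer homology is the Lagrangian Floer homology of the graph and the diagonal in $M\times M$. The strips in the component $\cP_k$ lift to $W$, so $\hf_*(\tf^k)$ is the Floer homology of the pair $(L_{\tf^k},M)$ in $W$.

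The manifold $W$ is exact and has bounded geometry. Hence this group is unchanged by compactly supported Hamiltonian isotopies and by compactly supported changes of the almost complex structure. By Lemma~\ref{lem:shrink}, we may replace $L_{\tf^k}$ by an exact Lagrangian inside a Weinstein neighborhood $D^*M$ of the diagonal.

On $D^*M$ the form $\beta$ differs from the canonical $1$-form by an exact form, since both vanish on the diagonal. Take an almost complex structure of contact type along $\partial D^*M$. The integrated maximum principle \cite[Lemma~7.2]{AS} keeps all strips in $D^*M$. The group may thus be computed in $T^*M$, where Theorem~\ref{thm:nearby} applies.
\end{proof}

\subsection{Local Floer homology}
An isolated contractible fixed point $x$ of $f^k$ has a local Floer homology $\hf^\loc_*(x)$. This group, with its grading relative to $\Delta(x)$, depends only on the germ of $f^k$ at $x$. Every symplectic germ is Hamiltonian, so the results of \cite{Gi,GG10} apply. We need the following ones.
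\begin{enumerate}[label=(L\arabic*)]
\item If all contractible fixed points of $f^k$ are isolated and $\hf_j(\tf^k)\neq0$, then $\hf^\loc_j(x)\neq0$ for one of them.
\item If $\hf_j^\loc(x)\neq0$, then $|j-\Delta(x)|\leq n$. Equality can hold only if $df^k_x$ is unipotent.
\item Let $x$ be an isolated fixed point of $f$ with $df_x$ unipotent. If $\hf^\loc_{k\Delta(x)+n}(x^k)\neq0$ for infinitely many $k$, then the same holds for $k=1$; see \cite[Section~5]{GG10}.
\end{enumerate}

\section{Symplectically degenerate maxima and periodic orbits}\label{sec:sdm}

\begin{definition}
An isolated contractible fixed point $x$ of $f$ is a \emph{symplectically degenerate maximum} if $\hf^\loc_{\Delta(x)+n}(x)\neq0$.
\end{definition}

The goal of this section is the following counterpart of \cite[Theorem~1.17]{GG09}.

\begin{thm}\label{thm:sdm}
Let $x$ be a symplectically degenerate maximum of $f$ and let $\eps>0$. For every sufficiently large $k$, there is a contractible $k$-periodic point with action in $(k\cA(x),k\cA(x)+\eps)$.
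\end{thm}

\subsection{The local model}
We recall the description of such fixed points from \cite[Proposition~4.5]{Gi} and \cite[Proposition~5.8]{GG09}. Fix Darboux coordinates centered at $x$.

\begin{prop}\label{prop:model}
There are $1$-periodic Hamiltonians $K^i$, $i\geq1$, defined near $0$, whose time-one maps coincide with $f$ near $0$, such that:
\begin{enumerate}[label=(K\arabic*)]
\item for all $t$ we have $K^i_t(0)=0$, and $K^i_t<0$ on a punctured neighborhood of $0$ independent of $t$;
\item $\max_t\|d^2K^i_t(0)\|_i\to0$, where $|\cdot|_i$ is the Euclidean norm of a suitable symplectic basis and $\|\cdot\|_i$ is the associated norm on bilinear forms;
\item the linearized flows of all the $K^i$ at $0$ coincide.
\end{enumerate}
\end{prop}

Put $K=K^1$, and fix a small closed ball $V$ around $0$ on which (K1) holds for $K$. The map
\[
(t,z)\mapsto[t,(\varphi_K^t)^{-1}(z)]
\]
identifies $S^1\times V$ with a neighborhood of the orbit of $x$ in $M_f$. In these coordinates the suspension flow of $f$ is the Hamiltonian flow of $K$.

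Extend $K$ arbitrarily to a smooth function on $M_f$. For a function $H$ on $M_f$, let $\hf^{(a,b)}_*(H,k)$ be the filtered Floer homology on $\cP_k$ of the suspension flow perturbed by $H-K$. The choice $H=K$ thus corresponds to $f^k$. On $S^1\times V$ the perturbed flow is the ordinary Hamiltonian flow of $H$. We normalize the action and the index so that they are the ordinary ones for loops in $S^1\times V$. In particular, $\cA(x)=0$.

For a $1$-periodic Hamiltonian $H$ on $M$, we write $\hf_*^{(a,b)}(H^{(k)})$ for the usual Floer homology of its contractible $k$-periodic orbits.

\subsection{Decomposition of filtered Floer homology}
Let $U\subset V$ be the concentric open ball of half the radius.

\begin{lem}[cf.\ {\cite[Lemma~5.1]{GG09}} and {\cite[Section~3.1]{ABF}}]\label{lem:split}
There is $\eps_0>0$, depending only on $V$, with the following property. Suppose that $H$ equals a constant $c$ on $S^1\times(V\setminus U)$ and that
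\[
kc<a<b<a+\eps_0 .
\]
Let $\bar H$ be the Hamiltonian on $M$ equal to $H$ on $V$ and to $c$ elsewhere. Then $\hf_*^{(a,b)}(\bar H^{(k)})$ is a direct summand of $\hf_*^{(a,b)}(H,k)$. Among data satisfying these conditions, the splitting commutes with monotone homotopy maps and with the maps that increase $b$.
\end{lem}

\begin{proof}
The orbits meeting the shell $S^1\times(V\setminus U)$ are constant and have action $kc<a$. Hence each generator lies either in $S^1\times U$ or outside $S^1\times V$, and nondegeneracy can be achieved by a perturbation away from the shell.

Use the standard complex structure on the shell. There, Floer trajectories project to holomorphic curves in $V\setminus U$. The same holds for continuation trajectories of a linear monotone homotopy. By the monotonicity lemma, a trajectory that crosses the shell has energy at least some $\eps_0>0$, independent of $H$ and $k$.

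All the trajectories we count have energy at most $b-a<\eps_0$. Therefore the generators in $S^1\times U$ span a direct summand, and the trajectories between them stay in $S^1\times V$. The same argument applies to $\bar H$, which has no other generators with action in $(a,b)$. The two complexes coincide, as do the maps between such complexes.
\end{proof}

\subsection{Comparison Hamiltonians}
Let $B_r\subset U$ be the ball of radius $r$ around $0$, and let $e$ be a number greater than its displacement energy in $M$. By (K1) there is $\eta>0$ with $K<-\eta$ on $S^1\times(V\setminus B_{r/2})$. Choose a smooth function $P\colon M\to[-\eta,0]$ with
\[
P=0\ \text{ on }B_{r/2},\qquad P=-\eta\ \text{ outside }B_r .
\]
Then $P\geq K$ on $S^1\times V$.

Every Hamiltonian $H\leq0$ on $M$ determines, for $\delta>0$, a class
\[
\alpha(H)\in\hf_n^{(-\delta,\delta)}(H^{(k)}).
\]
It is the image of the fundamental class $[M]\in\hf_n^{(-\delta,\delta)}(0)$ under the monotone homotopy map. If $0\geq H\geq H'$, the monotone homotopy map takes $\alpha(H)$ to $\alpha(H')$.

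\begin{lem}\label{lem:dies}
If $k\eta>3e$, $\delta<e$ and $\eps>5e$, then $\alpha(P)$ maps to zero in $\hf_n^{(-\delta,\eps)}(P^{(k)})$.
\end{lem}

\begin{proof}
We use two estimates for Hamiltonians supported in $B_r$. First, the spectral invariant of $[M]$ is less than $2e$; see \cite{Sc,FGS}. Second, the boundary depth is less than $4e$; see \cite{Us11,Us13}. This means that a class in $\hf^{(-\infty,b)}$ which vanishes in the total homology already vanishes in $\hf^{(-\infty,b+4e)}$. Both estimates apply to $k(P+\eta)$.

By its definition, $\alpha(P)$ is the image of a class $\hat\alpha\in\hf_n^{(-\infty,\delta)}(P^{(k)})$ representing $[M]$. Since $-k\eta+2e<-\delta$, the class $[M]$ is also represented by some $\hat\alpha'\in\hf_n^{(-\infty,-\delta)}(P^{(k)})$. Since $\delta+4e<\eps$, the images of $\hat\alpha$ and $\hat\alpha'$ agree in $\hf_n^{(-\infty,\eps)}(P^{(k)})$. The image of $\hat\alpha'$ in $\hf_n^{(-\delta,\eps)}(P^{(k)})$ is zero.
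\end{proof}

\begin{lem}\label{lem:lives}
For every $k$ there are a constant $C\geq\max(\eta,\max|K|)$ and a $1$-periodic Hamiltonian $H_-$ on $M$ such that:
\begin{enumerate}
\item $H_-=-C$ outside $B_{r/2}$, and $H_-\leq K$ on $S^1\times V$;
\item $\alpha(H_-)\neq0$ for all sufficiently small $\delta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\kappa=1/k$. By (K2) we can choose $i$ with $K^i_t(z)\geq-\kappa|z|_i^2$ near $0$.

\emph{Step 1: a family of loops.} The germs $\zeta^t=\varphi_K^t\circ(\varphi^t_{K^i})^{-1}$ form a loop, and they are tangent to the identity by (K3). They therefore have generating functions $S_t=O(|z|^3)$, periodic in $t$, with $S_0=0$.

Let $\chi$ be a compactly supported cutoff function equal to $1$ near $0$. For small $\rho$ and all $s\in[0,1]$, the functions $s\chi(z/\rho)S_t(z)$ are $C^2$-small. They generate loops $\zeta_s^t$ of Hamiltonian diffeomorphisms supported in $B_{r/2}$, with $\zeta_0^t=\mathrm{id}$ and $\zeta_1^t=\zeta^t$ near $0$. The corresponding Hamiltonians $G^s$ are supported in $B_{r/2}$ and satisfy $G^s_t(z)=O(|z|^3)$ uniformly in $s$ and $t$. Near $0$ we have
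\begin{equation}\label{eq:comp}
K_t=G^1_t+K^i_t\circ(\zeta_1^t)^{-1}.
\end{equation}

\emph{Step 2: the Hamiltonian.} Put $C=\eta+\max|K|+\max_s\max|G^s|$. Choose a function $Q$ on $M$ which equals $-C$ outside a very small ball $B'=\{|z|_i<\rho'\}$. On $B'$ we require that it be a nonincreasing function of $|z|_i$, with $Q\leq-\kappa|z|_i^2$ and with equality near $0$. For a generic profile, the action spectrum of $Q^{(k)}$ is finite and the origin is the only orbit of zero action. Set
\[
H^s_t=G^s_t+Q\circ(\zeta_s^t)^{-1},\qquad H_-=H^1 .
\]

Take $\rho'$ small. On $\zeta^t_s(B')$ the quadratic term dominates the cubic one, so $H^s_t\leq0$ there. Elsewhere $H^s_t=G^s_t-C\leq0$. In the same way, $H_-\leq K$ holds on $\zeta_1^t(B')$ by \eqref{eq:comp}, and on the rest of $V$ by the choice of $C$. This proves (1).

\emph{Step 3: nonvanishing.} The flow of $H^s$ is $\zeta_s^t\circ\varphi_Q^t$, and $G^s_t(0)=0$. Hence the action spectrum of $(H^s)^{(k)}$ does not depend on $s$. An isospectral family induces isomorphisms of filtered Floer homology that commute with the monotone homotopy maps from a common upper bound; see \cite[Section~2]{GG09}. As $H^s\leq0$ for all $s$, it suffices to show that $\alpha(Q)\neq0$.

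Choose a Morse function $h$ on $M$ with $Q\leq h\leq0$, whose only local maximum is the origin, and such that $kh$ is $C^2$-small. For small $\delta$, the complexes of both $h^{(k)}$ and $Q^{(k)}$ in the interval $(-\delta,\delta)$ are generated by the origin. It has index $n$ in both, because $2k\kappa<2\pi$. In the first complex it represents $\alpha(h)$.

A continuation trajectory between these two generators has zero energy, so it is constant. The constant trajectory is regular, since the Hessians along the linear homotopy are negative definite and of $|\cdot|_i$-norm less than $2\pi/k$. Thus $\alpha(Q)\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sdm}}
We may assume that $\eps<\eps_0/2$. Choose $r$ so small that $e$ can be taken with $5e<\eps$. Construct $\eta$ and $P$ as above, and let $k$ be any integer with $k\eta>3e$.

Take $H_-$ from Lemma~\ref{lem:lives}, and regard it also as a function on $M_f$, equal to $-C$ outside $S^1\times V$. Extend $P|_V$ from $S^1\times V$ to a function $H_+\geq K$ on $M_f$. Then $H_+\geq K\geq H_-$ on $M_f$. Choose $\delta<e$ small enough for Lemma~\ref{lem:lives}. After slightly decreasing $\delta$ and $\eps$, we may suppose that all endpoints lie outside the action spectra.

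By Lemma~\ref{lem:split}, we can regard $\alpha(P)$ as a class in $\hf_n^{(-\delta,\delta)}(H_+,k)$. Its image under
\[
\hf_n^{(-\delta,\delta)}(H_+,k)\longrightarrow\hf_n^{(-\delta,\delta)}(K,k)\longrightarrow\hf_n^{(-\delta,\delta)}(H_-,k)
\]
is $\alpha(H_-)\neq0$. Hence its image $\alpha'$ in the middle group is nonzero.

By Lemmas~\ref{lem:split} and~\ref{lem:dies}, the class $\alpha(P)$ maps to zero in $\hf_n^{(-\delta,\eps)}(H_+,k)$. Consequently $\alpha'$ maps to zero in $\hf_n^{(-\delta,\eps)}(K,k)$. The exact sequence
\[
\hf_{n+1}^{(\delta,\eps)}(K,k)\longrightarrow\hf_n^{(-\delta,\delta)}(K,k)\longrightarrow\hf_n^{(-\delta,\eps)}(K,k)
\]
shows that its first group is nonzero. Therefore $f$ has a contractible $k$-periodic point with action in $(\delta,\eps)$. Since $\cA(x)=0$, this proves the theorem. \qed

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:kahler}}
Suppose that $f$ has finitely many contractible fixed points, and that infinitely many primes $p$ are not minimal periods of contractible periodic points.

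Let $p$ be such a prime and suppose that $\tf^p(y)=y$. The projection of $y$ is then fixed by $f$, so $\tf(y)=\gamma y$ for some $\gamma\in\Gamma$. By equivariance $\gamma^p=1$, and so $\gamma=1$ because $\Gamma$ is torsion free. Thus the contractible $p$-periodic points are exactly the contractible fixed points.

By Proposition~\ref{prop:total} and (L1), there are contractible fixed points $x$ and $y$ with
\[
\hf^\loc_{s_p+n}(x^p)\neq0,\qquad\hf^\loc_{s_p-n}(y^p)\neq0 .
\]
Passing to an infinite subset of the primes, we may assume that $x$ and $y$ do not depend on $p$. By (L2),
\[
s_p\leq p\Delta(x)\leq s_p+2n,\qquad s_p-2n\leq p\Delta(y)\leq s_p .
\]
It follows that $p\,|\Delta(x)-\Delta(y)|\leq4n$ for infinitely many $p$, so $\Delta(x)=\Delta(y)$. The inequalities then give $s_p=p\Delta(x)$. Hence
\[
\hf^\loc_{p\Delta(x)+n}(x^p)\neq0
\]
for infinitely many primes $p$. By (L2), $df_x^p$ is unipotent for all these primes, and therefore so is $df_x$. By (L3), $x$ is a symplectically degenerate maximum.

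Apply Theorem~\ref{thm:sdm} with $\eps=1$. For each large $p$ in our set, it gives a contractible fixed point $z$ with
\[
0<p\,(\cA(z)-\cA(x))<1 .
\]
This is impossible, since $\cA(z)$ takes only finitely many values. \qed

\subsection{Proof of Corollary~\ref{cor:all}}
Since $\mathrm{Out}(\Gamma)$ is finite, some iterate of the given map induces an inner automorphism of $\Gamma$. This iterate has an equivariant lift. Its flux lies in $\h^1(M;\R)=0$, so Theorem~\ref{thm:kahler} applies. \qed

\subsection{Proof of Theorem~\ref{thm:classes}}
Fix a lift $\tilde\phi$, and let $\tilde\phi_\aff$ be its affine part. A fixed point of $\phi$ with lift $x$ determines the class of $\tilde\phi(x)-x$ in $\Z^{2n}/(A-1)\Z^{2n}$, and similarly for $\phi_\aff$. Two fixed points of $\phi_\aff$ with the same class have lifts differing by an element of $\ker(A-1)$, so they lie in the same component of $\Fix(\phi_\aff)$. It is therefore enough to show that each class realized by $\phi_\aff$ is realized by $\phi$.

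After conjugating by a translation and changing the lift, we may assume that the class is zero and that $\tilde\phi_\aff=A$. Put $\tf=A^{-1}\tilde\phi$. This is an equivariant lift whose displacement has zero mean, so $L_{\tf}$ is exact by Lemma~\ref{lem:mean}. We need a point $x$ with $\tf(x)=A^{-1}x$.

The coordinates
\[
q=\tfrac12(x+y),\qquad p=\om(y-x,\cdot)
\]
identify $(W,\beta)$ with $(T^*\T^{2n},p\,dq)$. In these coordinates the graph of $A^{-1}$ is a linear Lagrangian subspace $\Lambda\subset T^*\R^{2n}$. It meets the zero section in the rational subspace $E=\ker(A-1)$, and its projection to the $p$-coordinate is the annihilator $E^\circ$.

For $(q,p)\in\Lambda$ and $p'\in E^\circ$, the number $p'(q)$ depends only on $p$ and $p'$. Since $\Lambda$ is Lagrangian, this defines a symmetric bilinear form on $E^\circ$. Extend it to a symmetric linear map $S\colon(\R^{2n})^*\to\R^{2n}$. Then
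\[
\Psi(q,p)=(q-Sp,\,p)
\]
is an exact symplectomorphism of $T^*\T^{2n}$. It takes the image of $\Lambda$ onto the conormal bundle of the closed subtorus $E/(E\cap\Z^{2n})$.

By Theorem~\ref{thm:nearby}, the closed exact Lagrangian $\Psi(L_{\tf})$ meets this conormal bundle. Hence $L_{\tf}$ meets the image of $\Lambda$. As the graph of $\tf$ is invariant under the diagonal action of $\Z^{2n}$, it meets $\Lambda$ itself. \qed

\subsection{Proof of Theorem~\ref{thm:tori}}
The $A$-invariant integral covectors span the annihilator of the rational subspace $(A-1)\R^{2n}$. Hence $\phi$ is rational exactly when
\[
b\in\Q^{2n}+(A-1)\R^{2n}.
\]
Conjugating by a translation, we may assume that $b\in\Q^{2n}$. The origin is then periodic for $\phi_\aff$. After passing to an iterate, we may assume that $\phi_\aff=A$.

Suppose first that $A$ has finite order. Then the affine part of some iterate of $\phi$ is the identity. By Lemma~\ref{lem:mean}, this iterate has an equivariant lift with zero flux. A constant symplectic form is the K\"ahler form of a flat metric, so Theorem~\ref{thm:kahler} gives infinitely many periodic points.

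Suppose now that $A$ has infinite order, and let $m\geq1$. Choose $k\geq1$ with $A^k\equiv1\pmod m$. The number of components of $\Fix(A^k)\subset\T^{2n}$ is the product of the nonzero elementary divisors of $A^k-1$. There is at least one such divisor, and each is divisible by $m$. Theorem~\ref{thm:classes}, applied to $\phi^k$, gives $\#\Fix(\phi^k)\geq m$. Since $m$ is arbitrary, $\phi$ has infinitely many periodic points. \qed

\end{document}
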